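\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\BB{\mathbb B}
\newcommand\DD{\mathbb D}
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\cS{\mathcal S}
\newcommand\pt{\mathsf{pt}}
\newcommand\ch{\mathsf{ch}}
\newcommand\st{\mathsf t}
\newcommand\sh{\mathsf h}
\newcommand\se{\mathsf e}
\newcommand\sn{\mathsf n}
\newcommand\Exp{\operatorname{Exp}}
\newcommand\wt{\widetilde}
\newcommand\oM{\overline M}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\title{\textbf{BPS invariants for descendents on $3$-folds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
We prove a Gopakumar-Vafa formula for the descendents of curves and points in the Gromov-Witten theory of every nonsingular projective $3$-fold. The BPS invariants are symmetric functions with integer coefficients, only finitely many are nonzero in each curve class, and multiple covers act by Adams operations.

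For toric $3$-folds, the same formula holds for stable pairs. It implies that each descendent of a curve class raises the order of the poles of the reduced series by at most one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}
Let $X$ be a nonsingular, connected, complex projective $3$-fold. For a curve class $\beta$, taken modulo torsion, let
$$d_\beta=\int_\beta c_1(T_X).$$
The primary Gromov-Witten invariants of $X$ are governed, through the Gopakumar-Vafa formula, by finitely many integer BPS invariants in each class $\beta$. In \cite{PT2}, Pandharipande and Thomas conjectured that the descendent series of stable pairs are rational, and asked what the BPS invariants should be when descendents are inserted.

We answer the question for the descendents of curves and points. After an explicit change of basis, the descendent partition function has exactly the Gopakumar-Vafa shape. The BPS invariant in genus $g$ and class $\beta$ becomes a symmetric function with integer coefficients. In Gromov-Witten theory, the result holds for every $X$, with no positivity hypothesis. For stable pairs, we obtain it for toric $X$.

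\subsection{Descendents}\label{desc}
Let $K=\Q(\!(u)\!)$. Let $\DD_X$ be the free supercommutative $K$-algebra on symbols
$$\tau_k(\gamma),\qquad k\geq 0,\quad \gamma\in H^{\geq 4}(X,\Q),$$
which are linear in $\gamma$. If $\gamma$ has real degree $|\gamma|$, we give $\tau_k(\gamma)$ degree $k-1+|\gamma|/2$. As usual, $\tau_k(\gamma)$ is the insertion $\psi^k\,\mathrm{ev}^*\gamma$ at a marked point. For $D\in\DD_X$, let
$$Z_{GW}(X;D)=\sum_\beta v^\beta\sum_g u^{2g-2}\int_{[\oM'_{g,n}(X,\beta)]^{vir}}D .$$
The prime denotes possibly disconnected domains with no contracted connected components. The coefficient of $v^\beta$ involves only the part of $D$ of degree $d_\beta$. The coefficient of $v^0$ is the constant term of $D$.

A polynomial $F\in K[c_1,\tau_0,\tau_1,\ldots]/(c_1^2)$ with no terms in $c_1$ alone defines elements $F(\gamma)\in\DD_X$ by the rule
\begin{equation}\label{diag}
\big(c_1^j\,\tau_{k_1}\cdots\tau_{k_\ell}\big)(\gamma)=
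(\tau_{k_1}\otimes\cdots\otimes\tau_{k_\ell})\,\Delta_*\big(c_1(T_X)^j\gamma\big),
\end{equation}
where $\Delta\colon X\to X^\ell$ is the small diagonal. By the coassociativity of $\Delta$, the rule is compatible with the substitution of polynomials.

Define polynomials $\st_1,\st_2,\ldots$ by the triangular relation
\begin{equation}\label{tdef}
\sum_{k\geq0}\tau_k\,z^{k+1}=
\sum_{\ell\geq1}\frac{u^{2\ell-2}}{\ell!}\sum_{\mu\in\Z_{>0}^\ell}
\frac{z^{|\mu|+\ell-1}}{\prod_{j=1}^{|\mu|}(j+zc_1)}\ \prod_{i=1}^\ell\mu_i\st_{\mu_i}\,.
\end{equation}
Then $\st_m=(m-1)!\,\tau_{m-1}+\ldots\,$. For example,
$$\st_1=\tau_0,\qquad \st_2=\tau_1+c_1\tau_0,\qquad
\st_3=2\tau_2+3c_1\tau_1-\frac{u^2}{2}\tau_0^2 .$$
The elements $\st_m(\gamma)$ generate $\DD_X$.

\subsection{BPS invariants}\label{bps}
Let $A(X)\subset H^4(X,\Z)$ be the subgroup generated by the classes of algebraic curves, and let $\pt$ be the point class. Fix
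$$\gamma_1,\ldots,\gamma_r\in A(X),\qquad m_1,\ldots,m_n\in\Z_{>0}.$$
Let $\mathbf y_1,\ldots,\mathbf y_r$ be infinite alphabets, and let $\mathsf{Sym}$ be the ring of symmetric functions with {\em integer} coefficients. Define
$$\Lambda=\mathsf{Sym}(\mathbf y_1)\otimes\cdots\otimes\mathsf{Sym}(\mathbf y_r)\otimes
\Z[\epsilon_1,\ldots,\epsilon_n]/(\epsilon_1^2,\ldots,\epsilon_n^2).$$
The Adams operation $\Psi_k\colon\Lambda\to\Lambda$ raises every variable to the power $k$. It sends the power sum $p_m$ to $p_{km}$, and kills $\epsilon_j$ if $k>1$. Let
$$\cS(u)=\frac{\sin(u/2)}{u/2},$$
and consider the insertion
$$\mathsf T=\sum_{a=1}^r\sum_{m\geq1}\frac{(-1)^{m-1}p_m(\mathbf y_a)}{m}\,
\frac{\st_m(\gamma_a)}{\cS(mu)}
+\sum_{j=1}^n\epsilon_j\,\frac{\st_{m_j}(\pt)}{\cS(u)\,\cS(m_ju)}\,.$$

\begin{thm}\label{main}
Let $X$ be a nonsingular projective $3$-fold. There exist unique elements $\sn_{g,\beta}\in\Lambda$, for $g\geq0$ and $\beta\neq0$, such that
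$$Z_{GW}\big(X;e^{\mathsf T}\big)=
\exp\left(\sum_{\beta\neq0}\sum_{g\geq0}\sum_{k\geq1}
\frac{\Psi_k(\sn_{g,\beta})}{k}\Big(2\sin\frac{ku}{2}\Big)^{2g-2}v^{k\beta}\right).$$
For each $\beta$, only finitely many $\sn_{g,\beta}$ are nonzero.
\end{thm}

We call the $\sn_{g,\beta}$ the {\em descendent BPS invariants}. For $r=n=0$, they are the usual Gopakumar-Vafa invariants. For $r=1$ and $n=0$, the symmetric function $\sn_{g,\beta}$ has degree $d_\beta$, so there is an integer invariant for each partition of $d_\beta$. Multiple covers now contribute also when $d_\beta>0$, which does not happen in the primary theory.

If $H^1(X,\cO_X)=H^2(X,\cO_X)=0$, then $H^{\geq4}(X,\Q)$ is spanned by curves and points. The BPS invariants then determine $Z_{GW}(X;D)$ for all $D\in\DD_X$.

\subsection{Stable pairs}
Let
$$\mathbb I^\bullet=\{\cO\to\mathbb F\}$$
be the universal complex on $X\times P_n(X,\beta)$, see \cite{PT1}. The descendents for stable pairs are
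$$\ch_{k+2}(\gamma)=\pi_{P*}\big(\pi_X^*\gamma\cdot\mathrm{ch}_{k+2}(\mathbb F)\big),\qquad k\geq0.$$
They are denoted by $\tau_k(\gamma)$ in \cite{PT2}. Let
$$Z_P(X;D)=\sum_{\beta}v^\beta\sum_n q^n\int_{[P_n(X,\beta)]^{vir}}D .$$
The change of basis now has a geometric form. Define
$$\sh_m(\gamma)=\frac1m\,\pi_{P*}\Big(\pi_X^*\gamma\cdot
c_{m+1}\big((\mathbb I^\bullet)^{\oplus m}\big)\Big).$$
Here $c_{m+1}$ is the first Chern class beyond the rank. With the convention \eqref{diag}, we have $\sh_m=(-1)^{m-1}m!\,\ch_{m+1}+\ldots\,$. Let
$$\mathsf H=\sum_{a=1}^r\sum_{m\geq1}\frac{(-1)^{m-1}p_m(\mathbf y_a)}{m}\,
\frac{\sh_m(\gamma_a)}{1-(-q)^m}
+\sum_{j=1}^n\frac{\epsilon_j\,\sh_{m_j}(\pt)}{(1+q)\big(1-(-q)^{m_j}\big)}\,,$$
and let $\Phi(x)=2-x-x^{-1}$.

\begin{thm}\label{pairs}
Let $X$ be a nonsingular projective toric $3$-fold. With the BPS invariants of Theorem \ref{main},
$$Z_P\big(X;e^{\mathsf H}\big)=
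\exp\left(\sum_{\beta\neq0}\sum_{g\geq0}\sum_{k\geq1}
\frac{\Psi_k(\sn_{g,\beta})}{k}\,\Phi\big((-q)^k\big)^{g-1}v^{k\beta}\right).$$
\end{thm}

The left side is computed by box counting with the descendent vertex of \cite{PT2}. Since $\Phi(-q)^{g-1}$ begins with $q^{1-g}$, the BPS invariants are determined by the moduli spaces $P_n(X,\beta)$ with $n\leq1$.

\subsection{Poles}
The BPS form is much more restrictive than rationality. We state the consequences for the {\em reduced} series, which are the coefficients of $v^\beta$ in $Z_P(X;D)/Z_P(X;1)$. If $X$ is Fano, then $Z_P(X;1)=1$.

\begin{thm}\label{poles}
Let $X$ be a nonsingular projective toric $3$-fold, and let
$$D=\prod_{i=1}^r\ch_{k_i+2}(\gamma_i)\cdot\prod_j\ch_{l_j+2}(\pt),
\qquad\gamma_i\in H^4(X,\Z).$$
\begin{enumerate}
\item[(i)] Every reduced series of $D$ is a finite sum of terms
$$\frac{L(q)}{\prod_{i=1}^r\big(1-(-q)^{a_i}\big)}\,,\qquad
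L\in\Q[q,q^{-1}],\quad 1\leq a_i\leq k_i+1.$$
\item[(ii)] Let $D'$ be the product of $D$ with $s$ descendents of $c_1(T_X)$. The reduced series of $D'$ are determined by the descendent BPS invariants. Their poles in $\C^*$ have order at most $r+2s$.
\end{enumerate}
\end{thm}

The bound on the order is independent of $\beta$ and of the descendent indices. For $\PP^3$, part (ii) covers the descendents of all classes of positive degree.

\subsection{Earlier work}
The formula of Gopakumar and Vafa \cite{GV} was extended to primary insertions on arbitrary $3$-folds by Pandharipande \cite{P1}. Integrality was proven by Zinger \cite{Z} and Ionel-Parker \cite{IP}, and finiteness by Doan-Walpuski \cite{DW} and Doan-Ionel-Walpuski \cite{DIW}. These results are the main input here. When $-K_X$ is nef, Pardon's theorem \cite{Par} transfers them to stable pairs.

The rationality of the descendent series was proven for toric $3$-folds by Pandharipande-Pixton \cite{PP1}, for Fano $3$-folds by Karpov-Moreira \cite{KM}, and for superpositive classes by Anderson-Joyce \cite{AJ}. See \cite{P2} for a survey. We know of no earlier BPS formula with descendents for $3$-folds. The shape of Theorem \ref{main} is that of the integrality conjectures for open strings \cite{LMV,OV}.

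Our method is to identify descendents on $X$ with primary invariants of blow-ups of $X$ along many curves of large degree. That the two theories are related by triangular systems goes back to Maulik-Pandharipande \cite{MP} and Hu-Li-Ruan \cite{HLR}. Closed formulas for multiplicities $0$ and $1$ along the center are given in \cite{HHKQ,Ke}. On surfaces, multiplicities are traded for tangency conditions in \cite{GPS,Bou}. Relation \eqref{tdef} is an equivariant genus $0$ form of the completed cycle formula of Okounkov-Pandharipande \cite{OP}, and the $\sh_m$ are, up to signs, the free cumulants of \cite{Bi}. Point descendents are compared with tangency conditions in genus $0$ in \cite{MS}. The idea of testing a universal descendent formula where Mumford's relation applies is taken from \cite{OOP}.

\subsection{Scope}
Theorem \ref{main} is proven in Sections \ref{degen}-\ref{integ}, and Theorems \ref{pairs} and \ref{poles} in Section \ref{sp}. The toric hypothesis of Theorem \ref{pairs} is used only for the descendent correspondence \eqref{corr}, which is conjectured for all $X$ \cite{PP2}. Theorem \ref{pairs} holds whenever \eqref{corr} does.

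The question of \cite{PT2} is not settled here for the descendents of the identity, of general divisors, or of non-algebraic classes. A different shape is needed for the identity: the degree $1$ series of $\ch_7(1)$ on $\PP^3$ has a triple pole at $q=-1$ \cite{P2}.

\section{Degeneration}\label{degen}

\subsection{States}
For a nonsingular projective surface $S$, let $\cF(S)$ be the free supercommutative $K$-algebra on symbols
$$\se_d(\alpha),\qquad d\geq1,\quad\alpha\in H^*(S,\Q),$$
which are linear in $\alpha$. Let $S\subset Y$ be a divisor in a nonsingular projective $3$-fold. For a curve class $b$ and an insertion $D$, the relative invariants are recorded by the {\em state}
$$|Y/S;D\rangle_b=\sum_{g,\ell}\sum_{\mu\in\Z_{>0}^\ell}
\frac{u^{2g-2+\ell}}{\ell!}\,
(\se_{\mu_1}\otimes\cdots\otimes\se_{\mu_\ell})\ 
\mathrm{ev}_*\Big(D\cap[\oM'_{g,n}(Y/S,b,\mu)]^{vir}\Big).$$
Here $\mu$ lists the ordered contact orders, $\mathrm{ev}$ is the evaluation map to $S^\ell$, and homology is identified with cohomology. The generating series of the states is the exponential of the corresponding series for connected domains.

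\subsection{Caps}
Let $\Gamma$ be a nonsingular connected projective curve, and let $N$ be a rank $2$ bundle on $\Gamma$. Set
$$\chi=\chi(\cO_\Gamma),\qquad c=\deg N+2\chi.$$
Let $\mathbf P$ be the projective completion of $N$, with divisor at infinity
$$E=\PP(N).$$
Let $\wt{\mathbf P}$ be the blow-up of $\mathbf P$ along the zero section. Denote by $\mathsf l$ the class of a line in a fiber of $\mathbf P\to\Gamma$, and by $f$ the class of an exceptional fiber.

Let $\DD_\Gamma$ be the free supercommutative $K$-algebra on symbols $\tau_k(a)$, linear in $a\in H^*(\Gamma,\Q)$. Rule \eqref{diag} defines elements $F(a)\in\DD_\Gamma$, with $c_1$ acting by the class $c\cdot\pt$. If $\iota$ embeds $\Gamma$ in a $3$-fold with normal bundle $N$, we read $\tau_k(a)$ as $\tau_k(\iota_*a)$. Then $F(a)$ becomes $F(\iota_*a)$.

Define a linear map $\sigma\colon\DD_\Gamma\to\cF(E)$ and elements $\sigma_{m,e}\in\cF(E)$ by
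$$\sigma(D)=\sum_{d\geq0}|\mathbf P/E;D\rangle_{d\mathsf l}\,,\qquad
\sigma_{m,e}=\sum_{d\geq0}|\wt{\mathbf P}/E;\tau_0(f)^e\rangle_{d\mathsf l-mf}\,,$$
for $m\in\Z$ and $e\in\{0,1\}$. Only fiber classes occur. We have
$$H^*(E)=H^*(\Gamma)\oplus H^*(\Gamma)\,\xi$$
for the hyperplane class $\xi$. Rank $2$ bundles of the same degree on $\Gamma$ are deformation equivalent. Hence, in terms of the above decomposition, $\sigma$ and $\sigma_{m,e}$ depend only on $\Gamma$ and $c$.

Grade the two algebras by
$$\deg\tau_k(a)=k+1+\frac{|a|}2,\qquad\deg\se_d(\alpha)=2d-1+\frac{|\alpha|}2 .$$

\begin{lem}\label{graded}
The map $\sigma$ preserves degrees, and $\sigma_{m,e}$ is homogeneous of degree $m+e$. The graded pieces of $\DD_\Gamma$ and $\cF(E)$ have equal finite dimensions.
\end{lem}

\begin{proof}
The unmarked relative moduli space of $\mathbf P/E$ in class $d\mathsf l$, with $\ell$ relative points, has virtual dimension $2d+\ell$. An insertion $D$ therefore yields a class of complex codimension $\ell-2d+\deg D$ in $E^\ell$. Adding $\sum_i(2\mu_i-1)=2d-\ell$ gives $\deg D$. For $\wt{\mathbf P}$, the virtual dimension is lower by $m$, and $\tau_0(f)$ has degree $1$. In particular, the sums over $d$ are finite.

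All generators have positive degree, and the correspondence
$$\tau_{2d-2+j}(a)\ \longleftrightarrow\ \se_d(a\,\xi^j),\qquad j=0,1,$$
preserves degree and parity. The last claim follows.
\end{proof}

\subsection{Large curves}\label{large}
Let $\Gamma\subset X$ have normal bundle $N$, and let $\pi\colon\wt X\to X$ be the blow-up along $\Gamma$. The exceptional divisor is $E$. We say $\Gamma$ is {\em large} for $\beta$ if no effective $1$-cycle of class $\beta$ contains $\Gamma$. This holds if $\Gamma$ has greater degree than $\beta$ with respect to a polarization.

\begin{lem}\label{rho}
If $\Gamma$ is large for $\beta$, there is a linear map $\rho_\beta\colon\cF(E)\to K$ satisfying
$$Z_{GW}(X;D)_\beta=\rho_\beta\big(\sigma(D)\big),\qquad
Z_{GW}\big(\wt X;\tau_0(f)^e\big)_{\pi^*\beta-mf}=\rho_\beta(\sigma_{m,e})$$
for all $D\in\DD_\Gamma$ and all $m,e$.
\end{lem}

\begin{proof}
Apply the degeneration formula \cite{Li} to the deformations to the normal cones of $\Gamma$ and of $E$,
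$$X\ \leadsto\ \wt X\cup_E\mathbf P,\qquad\wt X\ \leadsto\ \wt X\cup_E\wt{\mathbf P}.$$
In both cases, the insertions specialize to the second component. Both special fibers map to $X$, and the second component maps to $\Gamma$. Since $\Gamma$ is large, the part of a stable map in the second component has a fiber class. If it meets $E$ with degree $d$, the class is $d\mathsf l$ or $d\mathsf l-mf$ respectively. The part in $\wt X$ then has class $\pi^*\beta-df$. So both formulas hold with $\rho_\beta$ defined by pairing with the states $|\wt X/E;1\rangle_{\pi^*\beta-df}$.
\end{proof}

The same proof gives two variants. For several disjoint large curves, $\rho_\beta$ is multilinear, with one argument for each curve. If $X$ carries a relative divisor $S$ disjoint from $\Gamma$, the Lemma holds for states, and $\rho_\beta$ takes values in $\cF(S)$.

\section{Blow-ups along curves}

\subsection{Model geometry}
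We do not calculate $\sigma$ or $\sigma_{m,e}$. Instead, we compare them in a single geometry where $\rho$ turns out to be injective.

Fix $\Gamma$ and $c$. Let $S$ be the projective completion of the canonical bundle $K_\Gamma$, with zero section $\iota\colon\Gamma\to S$. Since $\iota$ is a section, $\iota_*$ is injective on cohomology. By adjunction,
\begin{equation}\label{adj}
[\Gamma]\cdot c_1(T_S)=0,\qquad[\Gamma]^2=-2\chi\cdot\pt .
\end{equation}
Let $L$ be the pull-back to $S$ of a line bundle of degree $c$ on $\Gamma$. Let
$$Y\to S$$
be the projective completion of $L$, with zero section $S_0$, infinity section $S_\infty$, and fiber class $\mathsf f$. The curve $\Gamma\subset S_0\subset Y$ has normal bundle $K_\Gamma\oplus L$ of degree $c-2\chi$, as required. It is large for all the classes $d\mathsf f$. Let $\wt Y$ be the blow-up of $Y$ along $\Gamma$.

Summing Lemma \ref{rho} over $d$, we obtain a linear map $\rho$ from $\cF(E)$ to the completion of $\cF(S)$ with
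$$\rho\big(\sigma(D)\big)=\sum_d|Y/S_\infty;D\rangle_{d\mathsf f}\,,\qquad
\rho(\sigma_{m,e})=\sum_d|\wt Y/S_\infty;\tau_0(f)^e\rangle_{d\mathsf f-mf}\,.$$
We will evaluate both right sides. A connected curve in these classes lies over a single point of $S$, so the evaluation map to $S^\ell$ factors through the small diagonal.

\subsection{Fiber integrals}
Let $\C^*$ act on $\PP^1$ with tangent weight $t$ at $0$.

\begin{lem}\label{onept}
Let $\mu\in\Z_{>0}^\ell$ and $d=|\mu|$. For connected domains of genus $0$,
$$\sum_{k\geq0}z^{k+1}\int_{[\oM_{0,1}(\PP^1/\infty,\mu)]^{vir}}\psi^k\,\mathrm{ev}^*[0]
=\frac{z^{d+\ell-1}}{\prod_{j=1}^d(j+tz)}\,.$$
\end{lem}

\begin{proof}
Denote the left side by $I(z)$. The virtual dimension is $d+\ell-1$, so $I(z)$ is divisible by $z^{d+\ell-1}$. The leading coefficient is a non-equivariant invariant. It equals $1/d!$ by the one-point formula of \cite[Section 3]{OP}.

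Now apply virtual localization \cite{GP,GrV}. Only the fixed loci with the marking over $0$ contribute. If the marking lies on a non-contracted component of degree $j\leq d$, then $\psi=-t/j$, and the contribution is a multiple of $z/(j+tz)$. Otherwise, the marking lies on a maximal contracted subcurve with $e$ attaching nodes. Since the genus is $0$, the complement of the subcurve has $e$ connected components, each carrying a relative point. Hence $e\leq\ell$. Since $\psi^{e-1}=0$ on $\oM_{0,e+1}$, the contribution is a polynomial in $z$ of degree at most $\ell-1$.

Therefore $I(z)\prod_{j=1}^d(j+tz)$ is a polynomial of degree at most $d+\ell-1$. By the first paragraph, it equals $z^{d+\ell-1}$.
\end{proof}

We also require the evaluation of Bryan and Pandharipande \cite[Theorem 5.1]{BP}. For connected domains, with universal curve $\pi$ and universal map $\phi$,
\begin{equation}\label{cycap}
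\sum_{g\geq0}u^{2g-1}\!\!\int_{[\oM_g(\PP^1/\infty,(m))]^{vir}}\!\!
e\Big(R^1\pi_*\phi^*\big(\cO\oplus\cO(-1)\big)\Big)
=\frac{(-1)^{m-1}}{2m\sin(mu/2)}\,.
\end{equation}

\subsection{Descendent calculation}
The elements $\st_m(a)$, for $a$ in a homogeneous basis of $H^*(\Gamma)$, generate $\DD_\Gamma$ freely. So
$$\theta\colon\DD_\Gamma\to\cF(S),\qquad
\theta\big(\st_m(a)\big)=\frac{\se_m(\iota_*a)}{mu},$$
defines an injective algebra homomorphism. Let $\partial_k$ be the derivation of $\DD_\Gamma$ which sends $\tau_k(1)$ to $1$ and kills the other homogeneous generators $\tau_l(a)$. Let
$$\Omega=\exp\big(u^{-1}\se_1(1)\big).$$

\begin{lem}\label{wick}
There are polynomials $\mathsf b_{kl}=\mathsf b_{lk}$ in the $\tau_j(\pt)$, independent of $\Gamma$ and $c$, for which
$$\rho\big(\sigma(D)\big)=\Omega\cdot\theta\big(e^{-\chi\nabla}D\big),\qquad
\nabla=\sum_{k,l\geq0}\mathsf b_{kl}\,\partial_k\partial_l\,.$$
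\end{lem}

\begin{proof}
The space of connected relative maps to $Y$ in class $d\mathsf f$ is the bundle over $S$ associated to $L$ with fiber $\oM_{g,n}(\PP^1/\infty,\mu)$. Its virtual class is the fiberwise virtual class capped with $e(\mathbb E^\vee\otimes T_S)$, where $\mathbb E$ is the Hodge bundle. Modulo the Chern classes of $S$, this Euler class is $\lambda_g^2$, which vanishes for $g>0$ by Mumford's relation. We list the connected contributions by the number $n$ of markings.

If $n=0$, the virtual dimension is $d+\ell$. The push-forward to $S$ vanishes unless $d=\ell=1$, and is then a multiple of $[S]$. Only $g=0$ contributes to the multiple. We obtain $u^{-1}\se_1(1)$, which exponentiates to $\Omega$.

If $n>0$, pull the classes $a_i\in H^*(\Gamma)$ back to $S$. The class inserted at the $i^{th}$ marking is $[S_0]\cdot[\Gamma]\,a_i$. By \eqref{adj}, the factor $[\Gamma]$ kills the Chern classes of $S$, so only $g=0$ contributes. The push-forward to $S$ is
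$$[\Gamma]^n\,a_1\cdots a_n\cdot W\big(c_1(L)\big),$$
where $W(t)$ is the corresponding equivariant genus $0$ invariant of $\PP^1/\infty$.
\begin{itemize}
\item For $n=1$, compare Lemma \ref{onept} with \eqref{tdef}. The insertion $\tau_k(a)$ contributes exactly $\theta(\tau_k(a))$.
\item For $n=2$, only the insertions $\tau_k(1)\tau_l(1)$ contribute, and the push-forward is $-2\chi\,W(0)\cdot\pt$. The contribution has the form $-2\chi\,\theta(\mathsf b_{kl})$, with $\mathsf b_{kl}$ as in the statement.
\item For $n\geq3$, the contribution vanishes.
\end{itemize}
The disconnected state of a monomial $D$ is therefore $\Omega$ times a sum over the partitions of the factors of $D$ into singletons and pairs. The sum is the expansion of $\theta(e^{-\chi\nabla}D)$.
\end{proof}

\begin{lem}\label{inj}
The map $\rho$ is injective.
\end{lem}

\begin{proof}
The operator $\nabla$ is locally nilpotent, so $e^{-\chi\nabla}$ is invertible. By Lemma \ref{wick}, $\rho\circ\sigma$ is injective. Hence $\sigma$ is injective. By Lemma \ref{graded}, $\sigma$ is then bijective, and the claim follows.
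\end{proof}

\subsection{Blow-up calculation}
Define series with coefficients in $\DD_\Gamma$ by
$$\mathsf A(y)=\sum_{m\geq1}\frac{(-1)^{m-1}y^m}{m}\,\frac{\st_m(1)}{\cS(mu)}\,,\qquad
\mathsf B(y)=\sum_{m\geq1}(-1)^{m-1}y^m\,\frac{\st_m(\pt)}{\cS(mu)}\,.$$

\begin{lem}\label{blown}
There is a constant $\kappa\in K$, independent of $\Gamma$ and $c$, for which
$$\sum_my^m\rho(\sigma_{m,e})=\Omega\cdot
\theta\Big(\big(\kappa y^{-1}+\mathsf B(y)\big)^e\exp\mathsf A(y)\Big).$$
\end{lem}

\begin{proof}
The fibers of $\wt Y\to S$ over $\Gamma$ have two components, of classes $f$ and $f'=\mathsf f-f$. The class
$$d\mathsf f-mf=df'+(d-m)f$$
is effective only if $d\geq m$. The space of connected unmarked relative maps in this class has virtual dimension $(d-m)+\ell$. We push the virtual class forward to $S$.

If $m=0$, the result vanishes unless $d=\ell=1$. It is then a multiple of $[S]$, which can be calculated over $S\setminus\Gamma$. As before, we obtain the factor $\Omega$.

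If $m\neq0$, the moduli space lies over $\Gamma$. The result vanishes unless $(d-m)+\ell\leq1$, which leaves two cases.
\begin{enumerate}
\item[(a)] $d=m$ and $\ell=1$. The maps cover a curve of class $f'$, whose normal bundle is $\cO\oplus\cO(-1)$, with full contact at $S_\infty$. The push-forward is a multiple of $[\Gamma]$, given by \eqref{cycap}. The contribution is
$$\frac{(-1)^{m-1}}{2m\sin(mu/2)}\,\se_m(\iota_*1)
=\theta\left(\frac{(-1)^{m-1}}{m}\,\frac{\st_m(1)}{\cS(mu)}\right).$$
\item[(b)] $d=\ell=0$ and $m=-1$. The maps have degree $1$ onto a curve of class $f$, again with normal bundle $\cO\oplus\cO(-1)$. The push-forward is a universal multiple of $[\Gamma]$. It has dimension $1$ and there are no relative points, so it contributes nothing without an insertion.
\end{enumerate}
The case $e=0$ follows by exponentiation.

The class $f$ is the product of the exceptional divisor with the pull-back of $\pt\in H^2(\Gamma)$. By the divisor equation, inserting $\tau_0(f)$ multiplies each of the above push-forwards by $m$ times this pull-back. Case (a) then gives $\theta(\mathsf B)$, and case (b) gives $\kappa y^{-1}$.
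\end{proof}

\subsection{The blow-up formula}
In the K\"unneth decomposition of the small diagonal of $\Gamma^\ell$, a term with one factor equal to $1$ has all other factors equal to $\pt$. Hence, for a polynomial $F$ as in Section \ref{desc}, the element $\partial_k(F(1))$ is the value of $\partial F/\partial\tau_k$ at $c_1=0$ and $\tau_j=\tau_j(\pt)$. The series
$$\mathsf G(y)=\sum_{m\geq2}\mathsf G_m\,y^m=\sum_{k,l}\mathsf b_{kl}\,
\partial_k\mathsf A(y)\,\partial_l\mathsf A(y)$$
therefore involves only point descendents, and is independent of $\Gamma$ and $c$. The $\partial_k$ kill point descendents, so $\nabla^je^{\mathsf A}=\mathsf G^je^{\mathsf A}$ and
$$e^{-\chi\nabla}\Big(\big(\kappa y^{-1}+\mathsf B\big)^e\exp(\mathsf A+\chi\mathsf G)\Big)
=\big(\kappa y^{-1}+\mathsf B\big)^e\exp\mathsf A.$$
By Lemmas \ref{wick}, \ref{inj}, and \ref{blown}, we conclude
\begin{equation}\label{capid}
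\sum_my^m\sigma_{m,e}=\sigma\Big(\big(\kappa y^{-1}+\mathsf B(y)\big)^e
\exp\big(\mathsf A(y)+\chi\mathsf G(y)\big)\Big).
\end{equation}
Equation \eqref{capid} concerns only the caps, so it may be used in any $3$-fold.

The {\em type} of a curve $\Gamma\subset X$ is the pair
$$\big([\Gamma],\chi(\cO_\Gamma)\big)\in A(X)\oplus\Z.$$
For $(\gamma,\chi)\in A(X)\oplus\Z$, let
$$\mathsf V_m(\gamma,\chi)=\frac{(-1)^{m-1}}{m}\,\frac{\st_m(\gamma)}{\cS(mu)}
+\chi\,\mathsf G_m\ \in\DD_X.$$
The element $\mathsf V_m$ is {\em additive} in the type. Equation \eqref{capid} and the multilinear form of Lemma \ref{rho} yield the following result.

\begin{prop}\label{blowup}
Let $\Gamma_1,\ldots,\Gamma_M\subset X$ be disjoint, nonsingular, connected curves of types $\nu_1,\ldots,\nu_M$, all large for $\beta$. Let $\wt X$ be the blow-up along their union, with exceptional fibers $f_i$. For every subset $J\subset\{1,\ldots,M\}$,
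\begin{multline*}
\sum_{a_1,\ldots,a_M\in\Z}y_1^{a_1}\cdots y_M^{a_M}\ 
Z_{GW}\Big(\wt X;\prod_{j\in J}\tau_0(f_j)\Big)_{\pi^*\beta-\sum a_if_i}\\
=Z_{GW}\bigg(X;\prod_{j\in J}\big(\kappa y_j^{-1}+\mathsf B(y_j)\big)\cdot
\exp\sum_{i=1}^M\sum_{m\geq1}\mathsf V_m(\nu_i)\,y_i^m\bigg)_{\beta}.
\end{multline*}
\end{prop}

\section{Integrality}\label{integ}

\subsection{Primary insertions}\label{prim}
Let
$$\BB=\bigoplus_{g\geq0}\Z\cdot\Big(2\sin\frac u2\Big)^{2g-2}\subset K.$$
Let $W$ be a nonsingular projective $3$-fold. For a class $b\neq0$, let
$$F_b(\delta_1,\ldots,\delta_n)=\sum_{g\geq0}u^{2g-2}
\int_{[\oM_{g,n}(W,b)]^{vir}}\prod_{i=1}^n\mathrm{ev}_i^*\delta_i$$
be the connected primary series. We use the following two results. They are proven for symplectic $6$-manifolds, and apply to $W$ by \cite{Sie}.
\begin{enumerate}
\item[(A)] \cite{IP,DIW} There are elements $N_b(u)\in\BB$, for the classes with $d_b=0$, satisfying
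$$\sum_{d_b=0}F_b\,v^b=\sum_{d_b=0}\sum_{k\geq1}\frac1k\,N_b(ku)\,v^{kb}.$$
\item[(B)] \cite[Theorem 1.5]{Z}, \cite{DW} If $d_b=n>0$ and $\delta_i\in H^4(W,\Z)$, then
$$F_b(\delta_1,\ldots,\delta_n)\in\cS(u)^n\cdot\BB.$$
\end{enumerate}

Extend $\Psi_k$ by $u\mapsto ku$ and $v^b\mapsto v^{kb}$, and let
$$\Exp(F)=\exp\sum_{k\geq1}\frac1k\Psi_k(F).$$
Every series in $v$ with constant term $1$ is $\Exp(F)$ for a unique series $F$ with constant term $0$. Together, (A) and (B) say
\begin{equation}\label{primary}
Z_{GW}\Big(W;\exp\sum_j\epsilon_j\frac{\tau_0(\delta_j)}{\cS(u)}\Big)=\Exp(F),
\end{equation}
where the coefficient in $F$ of every monomial in $v$ and the $\epsilon_j$ lies in $\BB$.

\subsection{Choice of curves}
Fix a sufficiently ample divisor $H$ on $X$, and measure degrees by $H$.

\begin{lem}\label{curves}
For every integer $R$, there are types $\nu_1,\ldots,\nu_s$ of degree greater than $R$ with the following properties:
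\begin{enumerate}
\item[(i)] $\nu_1,\ldots,\nu_s$ generate the group $A(X)\oplus\Z$,
\item[(ii)] for every $M$, there exist $sM$ disjoint, nonsingular, connected curves in $X$, with $M$ of each type $\nu_i$.
\end{enumerate}
\end{lem}

\begin{proof}
We make a finite list of reduced curves $C\subset X$, at worst nodal. It consists of:
\begin{itemize}
\item the empty curve,
\item nonsingular curves whose classes generate $A(X)$, which exist by Hironaka's smoothing theorem \cite{Hir},
\item the union $C'$ of two general complete intersections of class $H^2$ through a common point, and the disjoint union $C''$ of two general complete intersections of class $H^2$.
\end{itemize}
The last two curves have the same class, and $\chi(\cO_{C''})=\chi(\cO_{C'})+1$.

For each $C$ in the list, the blow-up $X_C$ of $X$ along $C$ is an irreducible $3$-fold with isolated singularities. Choose $k\gg0$ so that $kH-E_C$ is very ample on every $X_C$. Let $\Gamma\subset X_C$ be the intersection of two general members of this system. By Bertini's theorem, $\Gamma$ is nonsingular and connected. Its class in $X$ is $k^2H^2-[C]$. We may assume the degree exceeds $R$ and the degrees of all the curves in the list.

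The exceptional fibers of $X_C\to X$ are lines in the projective embedding, and $\Gamma$ contains none of them. Since $\Gamma$ is a linear section, it meets each fiber in at most one reduced point. So $\Gamma$ is embedded in $X$.

The two surfaces cut out the reduced complete intersection $Z=C\cup\Gamma$ in $X$. The linkage sequence \cite{PS},
$$0\to\omega_C\otimes\omega_Z^{-1}\to\cO_Z\to\cO_\Gamma\to0,$$
shows the type of $\Gamma$ is
$$\Big(k^2H^2-[C],\ \ \chi(\cO_Z)+\chi(\cO_C)+(K_X+2kH)\cdot C\Big).$$
The integer $\chi(\cO_Z)$ does not depend on $C$. The types obtained from $C'$ and $C''$ differ by $(0,1)$. Comparison with the empty curve gives all the classes $[C]$. Property (i) follows.

For (ii), choose the curves one at a time. No curve already chosen is a component of $C$, so the preimage of their union in $X_C$ has dimension at most $1$. A general $\Gamma$ avoids it.
\end{proof}

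\subsection{Theorem \ref{main}}
Write $Z_{GW}(X;e^{\mathsf T})=\Exp(F)$. We must show the coefficient $F_\beta$ of $v^\beta$ lies in $\Lambda\otimes\BB$. Uniqueness is then clear. Fix $R$, and work modulo the classes $\beta$ of degree greater than $R$. Let $\nu_1,\ldots,\nu_s$ be the types of Lemma \ref{curves}.

Introduce infinite alphabets $\mathbf z_1,\ldots,\mathbf z_s$ and variables $\mathbf w=(w_1,\ldots,w_n)$. Let
$$\Lambda'=\mathsf{Sym}(\mathbf z_1)\otimes\cdots\otimes\mathsf{Sym}(\mathbf z_s)\otimes
\Z[\mathbf w,\epsilon_1,\ldots,\epsilon_n]/(\epsilon_1^2,\ldots,\epsilon_n^2),$$
where $\Psi_k$ again raises all variables to the power $k$. Consider the insertion
$$\mathsf U=\sum_{m\geq1}\Big(\sum_{i=1}^s\mathsf V_m(\nu_i)\,p_m(\mathbf z_i)
+\mathsf V_m(\nu_1)\,p_m(\mathbf w)\Big)+\sum_{j=1}^n\epsilon_j\frac{\mathsf B(w_j)}{\cS(u)}\,,$$
and write $Z_{GW}(X;e^{\mathsf U})=\Exp(F')$. By the dimension constraint, $F'_\beta$ lies in $\Lambda'\otimes K$. We first prove
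\begin{equation}\label{claim}
F'_\beta\in\Lambda'\otimes\BB.
\end{equation}

Set all but $M$ variables of each alphabet $\mathbf z_i$ to $0$. By Lemma \ref{curves}, we can choose disjoint curves, one of type $\nu_i$ for each remaining variable of $\mathbf z_i$ and one of type $\nu_1$ for each $w_j$. All are large for the classes under consideration. Let $\wt X$ be the blow-up, and let $f_j$ be the exceptional fiber associated to $w_j$. By Proposition \ref{blowup},
$$Z_{GW}\Big(\wt X;\exp\sum_j\epsilon_j\frac{\tau_0(f_j)}{\cS(u)}\Big)
=\exp\Big(\sum_j\frac{\kappa\,\epsilon_j}{w_j\,\cS(u)}\Big)\cdot Z_{GW}\big(X;e^{\mathsf U}\big).$$
On the left, the variables $v,\mathbf z,\mathbf w$ record the curve class in $\wt X$. So the Adams operations of $\Lambda'$ agree with those of Section \ref{prim} for $W=\wt X$. The first factor on the right affects only the terms with $\beta=0$ in the argument of $\Exp$. By \eqref{primary}, for $\beta\neq0$, the coefficient in $F'_\beta$ of every monomial in the remaining variables lies in $\BB$. Since $M$ is arbitrary, \eqref{claim} follows.

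Next, we pass to formal differences of curves. By Lemma \ref{curves}, there are integers $e_{ia}$ with
$$(\gamma_a,0)=\sum_{i=1}^se_{ia}\,\nu_i .$$
Define a ring homomorphism $\varpi\colon\Lambda'\to\Lambda[\mathbf w]$, fixing the $w_j$ and $\epsilon_j$, by
$$p_m(\mathbf z_i)\ \longmapsto\ \sum_{a=1}^re_{ia}\,p_m(\mathbf y_a)-\delta_{i1}\,p_m(\mathbf w).$$
The map $\varpi$ is defined over $\Z$. Indeed, $\mathsf{Sym}$ is freely generated by the coefficients of $\exp\sum_mp_mx^m/m$, and $\varpi$ sends this series to a product of integer powers of series of the same kind. Since $\varpi$ commutes with the $\Psi_k$,
$$Z_{GW}\big(X;e^{\varpi(\mathsf U)}\big)=\Exp\big(\varpi(F')\big),\qquad
\varpi(F'_\beta)\in\Lambda[\mathbf w]\otimes\BB.$$
By the additivity of $\mathsf V_m$, the terms $\mathsf G_m$ and $p_m(\mathbf w)$ cancel:
$$\varpi(\mathsf U)=\sum_{a=1}^r\sum_{m\geq1}\frac{(-1)^{m-1}p_m(\mathbf y_a)}{m}\,
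\frac{\st_m(\gamma_a)}{\cS(mu)}+\sum_{j=1}^n\epsilon_j\frac{\mathsf B(w_j)}{\cS(u)}\,.$$

Finally, we compare $\varpi(F')$ with $F$. They agree modulo the $\epsilon_j$. Let $J\subset\{1,\ldots,n\}$ be nonempty. Since $\Psi_k$ kills $\epsilon_j$ for $k>1$, the coefficients of $\prod_{j\in J}\epsilon_j$ in $F$ and $\varpi(F')$ may be calculated with the ordinary logarithm. They are therefore multilinear in the insertions which multiply the $\epsilon_j$. Hence the coefficient of $\prod_{j\in J}\epsilon_j$ in $F$ equals, up to sign, the coefficient of $\prod_{j\in J}\epsilon_jw_j^{m_j}$ in $\varpi(F')$. So $F_\beta\in\Lambda\otimes\BB$. Since $R$ is arbitrary, the proof is complete. \qed

\section{Stable pairs}\label{sp}

\subsection{Correspondence}
Let $X$ be a nonsingular projective toric $3$-fold. The descendent correspondence of Pandharipande-Pixton \cite{PP2} is made explicit in \cite[Theorem 6]{MOOP}. We require it only for classes in $H^{\geq4}(X)$. The products of such classes with each other, with $c_1^2$, and with $c_2$ vanish, and contracted components do not contribute. The correspondence then takes the following form.

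Let $\eta_k=\sum_{j=1}^k1/j$, with $\eta_0=0$, and let
$$\overline\tau_k=\tau_k+c_1\bigg(\eta_k\,\tau_{k-1}
-\frac{u^2}{2\cdot k!}\sum_{\substack{a+b=k-1\\ a,b\geq1}}a!\,b!\ \tau_{a-1}\tau_{b-1}\bigg).$$
Let $\mathfrak C$ be the algebra homomorphism defined by
$$\mathfrak C\big(\ch_{k+2}(\gamma)\big)=(iu)^{-k}\,\overline\tau_k(\gamma),
\qquad\gamma\in H^{\geq4}(X).$$
The series $Z_P(X;D)_\beta$ are rational in $q$, and
\begin{equation}\label{corr}
(-q)^{-d_\beta/2}\,Z_P(X;D)_\beta=(-iu)^{d_\beta}\,Z_{GW}\big(X;\mathfrak C(D)\big)_\beta
\end{equation}
after the change of variables $-q=e^{iu}$.

\subsection{Lagrange inversion}

\begin{lem}\label{lagr}
$\mathfrak C\big(\sh_m(\gamma)\big)=m\,(-iu)^{1-m}\,\st_m(\gamma)$.
\end{lem}

\begin{proof}
Let
$$\varphi(x)=1+u^2\sum_{m\geq1}m\,\st_m\,x^{m+1},\qquad
\varphi_{n,\ell}=[x^n]\,\frac{(\varphi-1)^\ell}{\ell!}\,,$$
where $[x^n]$ extracts a coefficient. Modulo $c_1^2$, relation \eqref{tdef} reads
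\begin{equation}\label{tdef2}
u^2\tau_k=\sum_{\ell\geq1}\frac{\varphi_{k+2,\ell}}{(k+2-\ell)!}
-c_1\sum_{\ell\geq1}\frac{\eta_{k+1-\ell}\ \varphi_{k+1,\ell}}{(k+1-\ell)!}\,.
\end{equation}
Let $x(w)$ solve $x=w\,\varphi(x)$. By Lagrange inversion, for $n\geq1$,
\begin{align}
[w^n]\Big(\frac xw\Big)^s&=\frac{s}{n+s}\,[x^n]\,\varphi^{n+s}\label{lag}\\
&=s\sum_{\ell\geq1}(n+s-1)\cdots(n+s-\ell+1)\,\varphi_{n,\ell}\,.\notag
\end{align}
Let $\mathsf L=\log(x/w)$. The coefficients of $s$ and $s^2$ give
\begin{align*}
[w^n]\,\mathsf L&=\sum_{\ell\geq1}\frac{(n-1)!}{(n-\ell)!}\,\varphi_{n,\ell}\,,\\
[w^n]\,\frac{\mathsf L^2}{2}&=\sum_{\ell\geq1}\frac{(n-1)!}{(n-\ell)!}\,
(\eta_{n-1}-\eta_{n-\ell})\,\varphi_{n,\ell}\,.
\end{align*}
By the first equation and \eqref{tdef2},
$$\mathsf L=u^2\sum_{k\geq0}(k+1)!\,\tau_k\,w^{k+2}\mod c_1.$$
Substituting in the definition of $\overline\tau_k$, we find
$$u^2\,\overline\tau_k=\frac{[w^{k+2}]\,\mathsf L}{(k+1)!}
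+c_1\bigg(\sum_{\ell\geq1}\frac{(\eta_k-\eta_{k+1-\ell})\,\varphi_{k+1,\ell}}{(k+1-\ell)!}
-\frac{[w^{k+1}]\,\mathsf L^2}{2\cdot k!}\bigg).$$
The bracket vanishes by the second equation.

The Chern polynomial of the universal complex satisfies
$$\log c_z(\mathbb I^\bullet)=\sum_{k\geq0}(-1)^k(k+1)!\ \mathrm{ch}_{k+2}(\mathbb F)\,z^{k+2}.$$
At $z=-iuw$, the substitution $\mathfrak C$ takes the right side to $-\mathsf L$. So $\mathfrak C$ takes $c_z\big((\mathbb I^\bullet)^{\oplus m}\big)$ to $(x/w)^{-m}$. By \eqref{lag} with $n=m+1$ and $s=-m$,
$$(-iu)^{m+1}\,m\,\mathfrak C(\sh_m)=-m\,[x^{m+1}]\,\varphi=-m^2u^2\,\st_m\,,$$
which is the claim.
\end{proof}

\subsection{Theorem \ref{pairs}}
Give $\ch_{k+2}(\gamma)$ the degree of $\tau_k(\gamma)$. Both sides of \eqref{corr} involve only the part of $D$ of degree $d_\beta$. So
$$Z_P(X;D)=Z_{GW}\big(X;\mathfrak C'(D)\big),\qquad
\mathfrak C'(D)=\big(-iu\,e^{iu/2}\big)^{\deg D}\,\mathfrak C(D),$$
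and $\mathfrak C'$ is again an algebra homomorphism. For $\gamma\in H^4(X)$, the degrees of $\sh_m(\gamma)$ and $\sh_m(\pt)$ are $m$ and $m+1$. Since
$$1-(-q)^m=-imu\,e^{imu/2}\,\cS(mu),$$
Lemma \ref{lagr} gives $\mathfrak C'(\mathsf H)=\mathsf T$. Moreover,
$$\Phi\big((-q)^k\big)=\Big(2\sin\frac{ku}2\Big)^2.$$
Theorem \ref{pairs} now follows from Theorem \ref{main}. By the finiteness in $g$, each coefficient is an identity between rational functions of $q$. \qed

\subsection{Theorem \ref{poles}}
The class $\ch_{k+2}$ is a polynomial in $\sh_1,\ldots,\sh_{k+1}$. Since $X$ has no odd cohomology, $\ch_{k+2}(\gamma)$ for $\gamma\in H^4(X)$ is a linear combination of $\sh_1(\gamma),\ldots,\sh_{k+1}(\gamma)$, with coefficients polynomial in the $\sh_m(\pt)$. To prove (i), we may therefore replace $D$ by
$$\prod_{i=1}^r\sh_{a_i}(\gamma_i)\cdot\prod_{j=1}^n\sh_{m_j}(\pt).$$

The quotient $Z_P(X;D)/Z_P(X;1)$ is a sum, over the set partitions of the factors of $D$, of products of connected series. The connected series of a block is read off from the coefficient of $\prod_ip_{a_i}(\mathbf y_i)\prod_j\epsilon_j$ in $\log Z_P(X;e^{\mathsf H})$, where $i$ and $j$ run over the block. By Theorem \ref{pairs}, each coefficient of $v^\beta$ in the connected series is a finite $\Q$-linear combination of the functions
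$$\Phi\big((-q)^k\big)^{g-1}\cdot\prod_i\big(1-(-q)^{a_i}\big)\cdot
\prod_j(1+q)\big(1-(-q)^{m_j}\big),\qquad g\geq0.$$
Here $k$ divides every $a_i$ in the block, and $k=1$ if the block contains a point descendent. We have $\Phi(x)=-(1-x)^2/x$. So the function is a Laurent polynomial unless the block consists of a single factor $\sh_{a_i}(\gamma_i)$. In that case, it is a Laurent polynomial divided by $1-(-q)^{a_i}$. Part (i) follows.

For (ii), we use the stationary Virasoro constraints \cite[Theorem 4]{MOOP}. Write $c_1=c_1(T_X)$. For $k\geq0$ and a product $D$ of descendents of classes of positive degree, the constraints say that the insertion $k!\,\ch_{k+2}(c_1)\,D$ has the same partition function as
$$\sum_{\substack{a+b=k+2\\ a,b\geq2}}(a-2)!\,b!\ \ch_a(c_1)\,\ch_b(\pt)\,D
+Q_kD+\mathsf R_kD+(k+1)!\,\mathsf R_{-1}\big(\ch_{k+1}(\pt)\,D\big).$$
Here $Q_k$ is a polynomial of degree at most $2$ in the descendents of $H^{\geq4}(X)$. The derivation $\mathsf R_k$ sends $\ch_i(\gamma)$ to a rational multiple of $\ch_{i+k}(\gamma)$. The symbols $\ch_0$ and $\ch_1$ are evaluated as constants.

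The first sum lowers $k$ and preserves $r$ and $s$. The other terms lower $s$ by $1$ and raise $r$ by at most $2$. By induction on $s$, and then on $k$, the series $Z_P(X;D')$ is a $\Q$-linear combination of series of the kind treated in (i), each with at most $r+2s$ descendents of $H^4(X)$. \qed

\subsection{Lines}
Let $X=\PP^3$, and let $L$ be the class of a line. In degree $1$, the series begin with $q^1$, so only genus $0$ BPS invariants occur. They are integrals over the Grassmannian $P_1(\PP^3,L)$ of lines.

Let $\sigma_1,\sigma_2$ be the Chern classes of the quotient bundle, with $\sigma_1^4=2$ and $\sigma_1^2\sigma_2=\sigma_2^2=1$. Let $H$ be the hyperplane class. The Koszul resolution of the universal line gives
$$c(\mathbb I^\bullet)=1+\frac{\sigma_2+\sigma_1H+H^2}{1-\sigma_1-2H}\,.$$
Hence
$$\sh_1(L)=\sigma_1,\quad\sh_2(L)=\sigma_1^2+2\sigma_2,\quad
\sh_3(L)=\sigma_1^3+6\sigma_1\sigma_2,\quad\sh_4(L)=20\,\sigma_2^2.$$
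For $r=1$, $\gamma_1=L$, and $n=0$, we find
\begin{align*}
\sn_{0,L}&=\frac1{12}p_1^4-p_1^2p_2+\frac54p_2^2+\frac83p_1p_3-5p_4\\
&=-2s_{(4)}+3s_{(3,1)}-5s_{(2,1,1)}+10s_{(1,1,1,1)}\,.
\end{align*}
The Schur coefficients are integers, as required. Setting every $p_m$ equal to $e$ gives
$$\frac{e(e-3)(e-4)(e-5)}{12}\,.$$
This is Cayley's count of the quadrisecant lines of an elliptic space curve of degree $e$, in agreement with Proposition \ref{blowup}.

The original descendents are recovered from
$$\ch_4=\frac16\sh_3-\frac14\sh_1^2,\qquad\ch_5=-\frac1{24}\sh_4+\frac16\sh_1\sh_2.$$
The integrals of $\sh_3(\pt)$, $\sh_1(\pt)^2$, $\sh_1(L)\sh_2(\pt)$, and $\sh_1(\pt)\sh_2(L)$ over the Grassmannian are $2$, $1$, $1$, and $3$. Theorem \ref{pairs} then yields
\begin{align*}
Z_P\big(\PP^3;\ch_4(\pt)\big)_L&=\frac1{12}q-\frac56q^2+\frac1{12}q^3,\\
Z_P\big(\PP^3;\ch_5(L)\big)_L&=\frac{q(q-1)(1-8q+q^2)}{6(1+q)}=-\frac16q+\frac53q^2+\ldots\ .
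\end{align*}
The first series agrees with \cite{P2}. The coefficient $5/3$ of the second agrees with direct integration over the flag variety $P_2(\PP^3,L)$.

\subsection{Multiple covers}
Let $X$ be the blow-up of $\PP^3$ along a line, with exceptional divisor $E$ and fiber class $f$. Let $\gamma\in H^4(X,\Z)$ satisfy $E\cdot\gamma=1$, and take $r=1$ and $n=0$.

The series in class $df$ begin with $q^d$. By induction on $d$, the only nonzero BPS invariant in the classes $df$ is $\sn_{0,f}=p_1$. The point descendents vanish in these classes, so Theorem \ref{pairs} gives
$$(-1)^{m-1}m!\ Z_P\big(X;\ch_{m+1}(\gamma)\big)_{mf}
=Z_P\big(X;\sh_m(\gamma)\big)_{mf}=\frac{q^m}{1-(-q)^m}\,.$$
The entire series is a multiple cover contribution. The leading coefficient can be checked directly: $P_m(X,mf)=\PP^m$, and $\sh_m(\gamma)$ is the $m^{th}$ power of the hyperplane class.

The insertion $\sh_m(\gamma)^j$ in class $jmf$ gives the $j^{th}$ power of the same series. So every root of unity occurs as a pole, and the bound on the order in Theorem \ref{poles}(i) is attained.

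\end{document}
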